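\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{lem}[Theo]{Lemma}
\newtheorem{prop}[Theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[Theo]{Definition}
\theoremstyle{remark}
\newtheorem*{remas}{Remarks}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\numberwithin{equation}{section}

\begin{document}
\title{Global well-posedness for axisymmetric Bingham and shear-thinning fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Cauchy problem in $\RR^3$ for incompressible non-Newtonian fluids with large axisymmetric data without swirl. We first prove the existence of a unique global strong solution for fluids with a positive viscosity at infinite shear rate. This covers the Bingham model with any yield stress and the Carreau model with any exponent $1\le p<2$. We then treat power-law fluids with no such viscosity, for $2-\eta_0\le p\le 2$, where $\eta_0>0$ is an absolute constant. In this case the $L^2$ norm of $\omega/r$ never exceeds its initial value, and we deduce its strong convergence in the inviscid limit.
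\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}
We consider a generalized Newtonian fluid filling the three-dimensional space:
\begin{equation}\label{sys}
\left\{\begin{array}{ll}
\partial_t v+v\cdot\nabla v-\dv S+\nabla\pi=0,\qquad (t,x)\in\RR_+\times\RR^3,\\
\dv v=0,\\
v_{|t=0}=v^0.
\end{array}\right.
\end{equation}
The stress $S$ is related to the strain rate $Dv=\frac12(\nabla v+\nabla v^T)$ by
$$S=h(|Dv|)\frac{Dv}{|Dv|}\quad\text{if }Dv\ne0,\qquad |S|\le h(0)\quad\text{if }Dv=0,$$
where the flow curve $h:\RR_+\to\RR_+$ is continuous and nondecreasing. The choice $h(s)=2\nu s$ gives the Navier-Stokes equations. The choice $h(s)=2\nu s+\tau_*$ gives the Bingham fluid with yield stress $\tau_*$. The choice $h(s)=2\nu s^{p-1}$ gives the power-law fluid, which is called shear-thinning when $p<2$.

For the Bingham fluid, Duvaut and Lions \cite{DL} constructed global weak solutions and proved their uniqueness in dimension two. In dimension three, Kim \cite{K} obtained strong solutions for short times or for small data. For laws of power type, weak solutions exist when $p>6/5$ \cite{DRW}. Global regularity and uniqueness for large data are known when $p\ge11/5$, see \cite{MNRR,P,BKP}. Below this exponent the available results are local in time \cite{BDR}, restricted to small data \cite{MNRR}, or conditional, see for instance \cite{LS}.

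For Newtonian fluids, large data can be handled under the following symmetry.
\begin{defi}
A vector field is \emph{axisymmetric without swirl} if $v=v^r(r,z)e_r+v^z(r,z)e_z$, where $(r,\theta,z)$ are the cylindrical coordinates.
\end{defi}
The vorticity of such a field is $\omega=\omega^\theta e_\theta$, and $\zeta:=\omega^\theta/r$ solves
\begin{equation}\label{zeta}
\partial_t\zeta+v\cdot\nabla\zeta=\frac1r\,(\curl\dv S)\cdot e_\theta .
\end{equation}
In the Newtonian case the right-hand side equals $\nu(\Delta+\frac2r\partial_r)\zeta$, so the Lebesgue norms of $\zeta$ do not increase. This is the basis of the global regularity theorem of Ladyzhenskaya \cite{L} and of Ukhovskii and Yudovich \cite{UY}; see also \cite{LMNP,A}. For a nonlinear law this identity is lost. The additional terms have the same order as the viscous term and are singular on the axis. To our knowledge, it has remained open whether the theorem of \cite{L,UY} holds for the Bingham fluid or for a law with exponent $p<2$.

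A source of critical order in the equation of $\zeta$ also appears for stratified fluids. Hmidi and Rousset \cite{HR} removed it, in the inviscid case, by a change of unknown. Sulaiman \cite{S} found a more flexible method, which tolerates viscosity. One keeps the source, dominates it by second derivatives, and recovers these derivatives from the dissipation. The resulting commutators are controlled by $\zeta$ through the axisymmetric Biot-Savart law. We likewise keep the source in \eqref{zeta} and control it by the dissipation, using weighted energy estimates, for two classes of laws.
\begin{itemize}
\item[(H1)] $h(s)=2\nu s+k(s)$, where $\nu>0$, the function $k\in C([0,\infty))\cap C^1((0,\infty))$ is nonnegative and nondecreasing, and $k'(s)\log^3s\to0$ as $s\to\infty$.
\item[(H2)] $h(s)=2\mu(s)s$, where $\mu\in C^1((0,\infty))$ is positive and $-\eta_0\le s\mu'(s)/\mu(s)\le0$.
\end{itemize}

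Solutions are defined by a variational inequality, as in \cite{DL}. Let $V$ be the space of divergence-free fields in $H^1(\RR^3)$, let $\langle\cdot,\cdot\rangle$ be the $L^2$ pairing, and set
$$J(v)=\int_{\RR^3}\Psi(|Dv|)\,dx,\qquad \Psi(s)=\int_0^sh.$$
\begin{defi}
A \emph{strong solution} is a field $v\in L^\infty_{loc}(\RR_+;V)$ with $\partial_tv\in L^2_{loc}(\RR_+;L^2)$ and $v(0)=v^0$ such that, for all $t>0$ and $u\in L^2(0,t;V)$,
\begin{equation}\label{VI}
\int_0^tJ(v)\le\int_0^t\Big(\langle\partial_tv+v\cdot\nabla v,u-v\rangle+J(u)\Big).
\end{equation}
A \emph{weak solution} is a field $v\in L^\infty_{loc}(\RR_+;L^2)\cap L^2_{loc}(\RR_+;V)$ such that, for all $u\in L^\infty_{loc}(\RR_+;V)$ with $\partial_tu\in L^2_{loc}(\RR_+;L^2)$ and almost all $t$,
\begin{equation}\label{WI}
\tfrac12\|(u-v)(t)\|_{2}^2+\int_0^tJ(v)\le\tfrac12\|u(0)-v^0\|_{2}^2+\int_0^t\Big(\langle\partial_tu,u-v\rangle+\langle v\cdot\nabla v,u\rangle+J(u)\Big).
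\end{equation}
\end{defi}
Strong solutions are weak solutions, and the choice $u=0$ shows that $J(v)\in L^1_{loc}(\RR_+)$. Our results are the following.

\begin{Theo}\label{th1}
Assume \textup{(H1)}. Let $v^0\in V$ be axisymmetric without swirl, with $J(v^0)<\infty$. Then \eqref{sys} has a global strong solution. It is axisymmetric without swirl and belongs to $L^2_{loc}(\RR_+;H^2)$. Every weak solution with the same data, symmetric or not, coincides with it.
\end{Theo}

\begin{Theo}\label{th2}
There is an absolute constant $\eta_0\in(0,\frac2{11}]$ for which the following holds under \textup{(H2)}. Let $v^0\in V$ be axisymmetric without swirl, with $J(v^0)<\infty$ and $\zeta^0\in L^2$. Then \eqref{sys} has a unique global strong solution. It is axisymmetric without swirl, belongs to $L^\infty(\RR_+;H^1)$, and satisfies
\begin{equation}\label{mono}
\|\zeta(t)\|_{2}\le\|\zeta^0\|_{2}\qquad\text{for all }t\ge0.
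\end{equation}
Suppose moreover that $\mu$ is bounded and $v^0\in H^3$. Let $v_\nu$ be the solution for the flow curve $\nu h$, and let $v_E$ be the solution of the Euler equations with data $v^0$. Then, for every $T>0$,
$$\lim_{\nu\to0}\ \sup_{t\le T}\Big(\|(v_\nu-v_E)(t)\|_{2}+\|(\zeta_\nu-\zeta_E)(t)\|_{2}\Big)=0.$$
\end{Theo}

\begin{remas}
$(1)$ No smallness is assumed on the data. Every smooth, compactly supported, divergence-free field that is axisymmetric without swirl is admissible in both theorems.\\
$(2)$ Hypothesis (H1) contains the laws of Bingham ($k=\tau_*$), Casson ($k=\tau_*+c\sqrt s$) and Powell-Eyring ($k=c\operatorname{arsinh}s$). For every $1\le p<2$ it contains the Carreau law $k=c(1+s^2)^{(p-2)/2}s$ and the Herschel-Bulkley law with a Newtonian part, $k=\tau_*+cs^{p-1}$.\\
$(3)$ Hypothesis (H2) contains $\mu(s)=c(\kappa^2+s^2)^{(p-2)/2}$ for all $\kappa\ge0$ and $2-\eta_0\le p\le2$. We have not computed $\eta_0$. We do not treat the pure power law with $p<2-\eta_0$, nor the range $2<p<11/5$, where a key term of our proof changes sign.
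\end{remas}

Let us describe the proofs. The $L^2$ estimate of $\zeta$ amounts to testing \eqref{sys} with $\curl(\omega/r^2)$. Without the weight $r^{-2}$, the stress would contribute with a good sign, by monotonicity. We must therefore control the commutator between this weight and the nonlinear stress. The natural tool, Hardy's inequality in the distance to the axis, fails by a logarithm.

For Theorem \ref{th1} we use the weight $(r^2+\delta^2)^{-1}$. It leaves some vortex stretching near the axis, which is harmless as long as the weighted enstrophy stays well below $\delta^{-3}$. We split the non-Newtonian stress into two parts. One has a Lipschitz constant small enough to absorb the logarithmic losses. The other is bounded and costs only $\delta^{-9/4}$, up to logarithms.

For Theorem \ref{th2} no logarithm can be afforded, and we keep the exact weight. The dissipation does not see the part of $\nabla^2v$ that is constant near the axis, and this part has two components. The first is controlled by a positive term that comes from the decrease of the viscosity. The second is controlled by a nonlinear Hardy inequality adapted to the zeros of $v^r/r$.

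Several ingredients come from earlier work. Testing with $\Delta v$ is classical for these fluids \cite{MNRR}. Modifications of the weight $r^{-2}$ appear in \cite{LMNP}, and Muckenhoupt weights in \cite{FL}. Logarithmic Hardy inequalities near the axis are used in \cite{LZ,W}. The unweighted estimates of $v^r/r$ in terms of $\zeta$ go back to \cite{HLL}.

Section \ref{S2} collects the tools and defines the approximate problems. The two commutator estimates are proved in Section \ref{S3}, and the theorems in Section \ref{S4}.

\section{Tools and functional spaces}\label{S2}
\subsection{Notation}
We write $\|\cdot\|_q$ for the norm of $L^q(\RR^3)$, and $A\lesssim B$ or $A=O(B)$ when $|A|\le CB$. Superscripts $r,\theta,z$ denote components, and subscripts $r,z$ denote partial derivatives. The open half-plane $\{(r,z):r>0\}$ is denoted by $\Pi$. We use Korn's inequality $\|\nabla v\|_q\lesssim\|Dv\|_q$ for $1<q<\infty$.

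\subsection{Axisymmetric fields}
Let $v$ be divergence-free and axisymmetric without swirl. Set
$$W=\frac{v^r}{r},\qquad a=W_r,\qquad b=W_z,\qquad \tau=b-\frac\zeta2.$$
The nonzero components of $D=Dv$ are
\begin{equation}\label{comp}
D^{\theta\theta}=W,\qquad D^{rr}=W+ra,\qquad D^{zz}=-2W-ra,\qquad D^{rz}=D^{zr}=r\tau.
\end{equation}
The Biot-Savart law and the identity $\Delta v=-\curl\omega$ give
\begin{equation}\label{BS}
W_{rr}+\frac3rW_r+W_{zz}=\zeta_z,\qquad \Delta v=r\zeta_z\,e_r-(r\zeta_r+2\zeta)\,e_z.
\end{equation}
We also have $\curl(v\cdot\nabla v)=v\cdot\nabla\omega-W\omega$ and $|\nabla\omega|^2=|\nabla\omega^\theta|^2+\zeta^2$.

Let $\mathcal C$ be the set of fields $v=\curl(-\Delta)^{-1}(\omega^\theta e_\theta)$ with $\omega^\theta\in C_c^\infty(\Pi)$. For $v\in\mathcal C$, the function $W$ is smooth on $\RR^3$, it satisfies $\nabla^jW=O((1+|x|)^{-3-j})$, and $a/r$ is bounded pointwise by the Hessian of $W$ in $\RR^3$. Multiplying the first equation of \eqref{BS} by $W$ gives
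$$\|\nabla W\|_2^2+2\pi\int W(0,z)^2\,dz=\langle\zeta,W_z\rangle,$$
and therefore
\begin{equation}\label{W6}
\|W\|_6\lesssim\|\zeta\|_2.
\end{equation}

\subsection{Weighted estimates}
The $A_2$ characteristic of a weight $m$ is the supremum, over all cubes, of the average of $m$ times the average of $m^{-1}$. We denote it by $[m]_{A_2}$. By the $A_2$ theorem \cite{Hy},
\begin{equation}\label{A2}
\|\partial_i\partial_j\Delta^{-1}f\|_{L^2(m)}\le C[m]_{A_2}\|f\|_{L^2(m)}.
\end{equation}
Fix a smooth radial function $0\le\varphi\le1$, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. For $0<\delta\le\frac14$ and $z_0\in\RR$, set
$$L=\log\frac1\delta,\qquad w=\frac1{r^2+\delta^2},\qquad\phi=\varphi^2(x-z_0e_z),\qquad\chi=\phi^2w.$$
For $v\in H^2$ divergence-free and axisymmetric without swirl, define
$$g=\phi\sqrt w\,\omega^\theta,\qquad \mathcal D=\int_{\RR^3}\Big(|\nabla g|^2+\frac{\delta^2w}{r^2}g^2\Big)dx,\qquad Y=\sup_{z_0}\|g\|_2^2.$$
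\begin{lem}\label{lw}
With absolute constants, and for every ball $B$ of radius $2$,
\begin{align}
\|g/r\|_2+\|\phi\sqrt w\,\nabla\omega\|_2&\lesssim L\mathcal D^{1/2}+\delta^{-1}\|\omega\|_2,\qquad \|g/r\|_2\lesssim L\mathcal D^{1/2},\label{w1}\\
\|\phi\sqrt w\,\nabla^2v\|_2&\lesssim L^2\mathcal D^{1/2}+L\delta^{-1}\|v\|_{H^1},\label{w2}\\
\|(1+\sqrt w)W\|_{L^2(B)}&\lesssim L\big(Y^{1/2}+\delta^{-1}\|v\|_2\big).\label{w3}
\end{align}
\end{lem}
\begin{proof}
For $r\le\delta$ we have $\delta^2w\ge\frac12$. For $\delta\le r\le2$ we have $g^2\le\log(2/\delta)\int_\delta^2g_r^2\,r\,dr$, because $g$ vanishes at $r=2$. This proves the bound on $g/r$. The rest of \eqref{w1} follows from $|\nabla\sqrt w|\le\sqrt w/r$ and $\sqrt w\le\delta^{-1}$.

The weight $m=\max(w,\frac15)$ equals $w$ on the support of $\phi$, and $[m]_{A_2}\lesssim L$. Indeed, consider a cube of side $\ell$. If its distance to the axis exceeds $\ell$, then $m$ is comparable to a constant on it. Otherwise the average of $m$ is $O(1+L(\ell+\delta)^{-2})$, and that of $m^{-1}$ is $O(\min(1,(\ell+\delta)^2))$.

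Applying \eqref{A2} to $\Delta(\phi v)=-\phi\curl\omega+2\nabla\phi\cdot\nabla v+v\Delta\phi$ and using \eqref{w1} gives \eqref{w2}. Applying it to $\curl(\phi v)$ and $\dv(\phi v)$ gives
$$\|\phi\sqrt w\,\nabla v\|_2\lesssim L(\|g\|_2+\delta^{-1}\|v\|_2).$$
The set $B\cap\{r\le\frac12\}$ is covered by a bounded number of unit balls centered on the axis, and there $w\ge1$ and $|W|\le|\nabla v|$. On $\{r\ge\frac12\}$ we have $(1+\sqrt w)|W|\lesssim|v|$. This proves \eqref{w3}.
\end{proof}

\subsection{Approximate problems}\label{approx}
Let $0<\eps\le1$. Under (H1), replace $k$ by $k_\eps(s)=\vartheta(s/\eps)k(s)$, where $\vartheta$ is smooth and nondecreasing, vanishes on $[0,\frac12]$ and equals $1$ on $[1,\infty)$. Under (H2), replace $\mu$ by $\mu_\eps(s)=\mu(\sqrt{s^2+\eps^2})$, which still satisfies (H2). In both cases the new stress $S_\eps$ is a monotone $C^1$ function of $D$ with bounded derivative, and $S_\eps(0)=0$. The corresponding functionals $J_\eps$ are convex and continuous on $H^1$, and they increase to $J$ as $\eps\downarrow0$. For $v\in H^2$,
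\begin{equation}\label{lap}
\langle\dv S_\eps(Dv),\Delta v\rangle=\sum_j\int\partial_jS_\eps(Dv):\partial_jDv\,dx\ \ge\
\begin{cases}\nu\|\Delta v\|_2^2&\text{under (H1)},\\ \int\mu_\eps|\nabla Dv|^2dx&\text{under (H2)}.\end{cases}
\end{equation}

\emph{Under \textup{(H1)}} we take $\nu=1$, which a rescaling allows. By \eqref{lap}, the Friedrichs approximations with radial Fourier cut-offs satisfy the usual inequality
$$\frac d{dt}\|\nabla v\|_2^2+\|\Delta v\|_2^2\lesssim\|\nabla v\|_2^6.$$
They preserve the symmetry and are compact in $L^2_TH^1_{loc}$. We obtain a solution $v\in C([0,T];H^1)\cap L^2_TH^2$ of the system with stress $S_\eps$, with $\partial_tv\in L^2_TL^2$. It is axisymmetric without swirl, and it can be continued as long as its $H^1$ norm is bounded.

\emph{Under \textup{(H2)}} we need a scheme that respects the weight $r^{-2}$. Let $\mathbb H$ be the space of divergence-free fields in $L^2$ that are axisymmetric without swirl. For $0<\lambda\le1$, consider the form
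$$q_\lambda(v)=\|\zeta\|_2^2+\lambda\|\omega\|_2^2\qquad\text{on}\quad\mathbb V=\{v\in\mathbb H\cap H^1:\zeta\in L^2\}.$$
It is closed, and it is densely defined because $\mathbb H\cap H^2\subset\mathbb V$. Let $B_\lambda$ be the associated self-adjoint operator on $\mathbb H$.
\begin{lem}\label{dom}
Let $v\in D(B_\lambda)$. Then $v\in H^2$, $\omega/r^2\in H^1$ and $B_\lambda v=\curl(\omega/r^2)-\lambda\Delta v$. Moreover, there are $v_j\in\mathcal C$ such that $\nabla v_j\to\nabla v$ and $\omega_j/r^2\to\omega/r^2$ in $H^1$.
\end{lem}
\begin{proof}
Let $\gamma=\curl(-\Delta)^{-1}B_\lambda v$. This field is directed along $e_\theta$, and it satisfies $\curl\gamma=B_\lambda v$ and $\|\gamma/r\|_2\le\|\nabla\gamma\|_2=\|B_\lambda v\|_2$. Testing the definition of $B_\lambda$ with the fields of $\mathcal C$ shows that $\gamma=(\lambda+r^{-2})\omega$. Hence $\gamma\in L^2$, as one sees by treating $r\le1$ and $r\ge1$ separately.

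Since $\gamma/r\in L^2$, the field $\gamma$ is a limit in $H^1$ of fields in $C_c^\infty(\Pi)e_\theta$. Finally, $\omega$ and $\omega/r^2$ are obtained from $\gamma$ by multiplication by $r^2/(1+\lambda r^2)$ and $1/(1+\lambda r^2)$. Both multipliers are bounded and Lipschitz.
\end{proof}
Let $P_n$ be the orthogonal projection of $L^2$ onto the spectral subspace $\mathbf 1_{[0,n]}(B_\lambda)\mathbb H$. By Lemma \ref{dom} and the closed graph theorem, the $L^2$ and $H^2$ norms are equivalent on this subspace. Therefore
\begin{equation}\label{gal}
\partial_tv+P_n(v\cdot\nabla v)=P_n\dv S_\eps(Dv),\qquad v(0)=P_nv^0,
\end{equation}
is an ordinary differential equation there, with a locally Lipschitz right-hand side. Its solution is global, because $\|v(t)\|_2$ does not increase.

\section{Commutator estimates}\label{S3}
We now estimate the contribution of the stress to the weighted enstrophy. We begin with the regularized weight.

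\begin{prop}\label{p1}
Assume \textup{(H1)} and set $\sigma(D)=k_\eps(|D|)D/|D|$. There are $\delta_0,C>0$, depending only on $k$, such that for $\delta\le\delta_0$ and for $v$ as in Lemma \ref{lw},
$$\big\langle\dv\sigma(Dv),\curl(\chi\omega)\big\rangle\le\tfrac14\mathcal D+C\delta^{-9/4}L^4\big(1+\|v\|_{H^1}^2\big).$$
\end{prop}
\begin{proof}
Let $K=\delta^{-1/8}$. Write $\sigma=\sigma_1+\sigma_2$, where $\sigma_1$ and $\sigma_2$ correspond to the nondecreasing functions $\min(k_\eps,k(K))$ and $(k_\eps-k(K))_+$. Then $\sigma_1$ is monotone and Lipschitz, with $|\sigma_1|\le k(K)\lesssim K$. The Lipschitz constant of $\sigma_2$ is at most $\kappa:=\sup_{s\ge K}k'(s)$, and $\kappa L^3\to0$ as $\delta\to0$. Denote the two contributions by $\mathrm I$ and $\mathrm{II}$, and note that
$$\curl(\chi\omega)=-\chi\Delta v+\nabla\chi\times\omega.$$

\underline{Estimate of $\mathrm I$.} We integrate by parts, which is justified by density since $\sigma_1=\sigma_1(Dv)\in H^1$:
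$$\mathrm I=-\sum_j\int\chi\,\partial_j\sigma_1:\partial_jDv+\int\sigma_1:\Big(\Delta v\otimes\nabla\chi-\sum_j\partial_j\chi\,\partial_jDv-\nabla(\nabla\chi\times\omega)\Big).$$
The first term is nonpositive, by monotonicity. We have $|\nabla\chi|\lesssim\phi w^{3/2}$, $|\nabla^2\chi|\lesssim\phi w^2$ and $\|w\|_{L^2(\operatorname{supp}\phi)}\lesssim\delta^{-1}$. Hence Lemma \ref{lw} gives
$$\mathrm I\le CK\delta^{-1}\big(\|\phi\sqrt w\,\nabla^2v\|_2+\|g/r\|_2\big)\le\tfrac18\mathcal D+CK^2\delta^{-2}L^4\big(1+\|v\|_{H^1}\big).$$

\underline{Estimate of $\mathrm{II}$.} We have $|\dv\sigma_2(Dv)|\lesssim\kappa|\nabla^2v|$ and
$$|\curl(\chi\omega)|\lesssim\phi\sqrt w\,\big(\phi\sqrt w\,|\nabla\omega|+|g|/r+\delta^{-1}|\omega|\big).$$
By \eqref{w1} and \eqref{w2}, it follows that $|\mathrm{II}|\lesssim\kappa L^3(\mathcal D+\delta^{-2}\|v\|_{H^1}^2)$. We conclude by taking $\delta_0$ small.
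\end{proof}

The next estimate concerns the exact weight.

\begin{prop}\label{p2}
There is an absolute constant $\eta_0>0$ with the following property. If $\mu\in C^1([0,\infty))$ is positive and $-\eta_0\le s\mu'(s)/\mu(s)\le0$, then for all $v\in\mathcal C$,
$$\Big\langle\dv\big(2\mu(|Dv|)Dv\big),\curl\frac{\omega}{r^2}\Big\rangle\le-\frac12\int_{\RR^3}\mu(|Dv|)\,|\nabla\zeta|^2dx.$$
\end{prop}
\begin{proof}
In this proof, integrals are taken over $\Pi$ with respect to $dr\,dz$, we write $\nabla=(\partial_r,\partial_z)$, and all constants are absolute. Pointwise relations hold almost everywhere, and quotients with a vanishing denominator are set to zero. On $\{Dv=0\}$ we have $a=\tau=0$ and, almost everywhere, $b=0$ and $\nabla|Dv|=0$.

Set $s=|Dv|$, $\mu=\mu(s)$ and $\eta=-s\mu'(s)/\mu(s)\in[0,\eta_0]$. Define
$$N^2=r^2|\nabla\zeta|^2+r^2|\nabla^2W|^2+a^2,$$
so that $|a|+r|\nabla a|+r|\nabla b|+r|\nabla\tau|\lesssim N$. By \eqref{comp},
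\begin{equation}\label{ds}
|W|\le s,\qquad r|a|+r|\tau|\lesssim s,\qquad s_r=\frac{2r\tau^2}{s}+O(N),\qquad|s_z|\lesssim|b|+N.
\end{equation}
The functions $b$ and $\tau$ are not controlled by $N$. To deal with them we introduce
$$E=\{s<r|b|\},\qquad\tilde s=\max(s,r|b|),\qquad\tilde\mu=\mu(\tilde s)\le\mu,$$
$$M=(W^2+r^2b^2)^{1/2},\qquad Q=\frac{rb^2}{M},\qquad Z=\frac{r\tau^2}{s}\,\mathbf 1_{E^c}.$$
Since $M\le\sqrt2\,\tilde s$ and $\zeta=2(b-\tau)$, we have
\begin{equation}\label{Q}
Q\le|b|,\qquad\frac{rb^2}{\tilde s}\lesssim Q,\qquad\text{and}\qquad|a|+|b|+|\tau|+|\zeta|\lesssim Q\quad\text{on }E.
\end{equation}
Outside $E$ we have $r|ab|/s\le N$ and $r|b\tau|/s\lesssim Q+Z$. Together with \eqref{ds} and \eqref{Q}, this gives
\begin{equation}\label{dmu}
s|\mu_r|+r(|a|+|\tau|)|\mu_z|\lesssim\eta\mu\,(N+Q+Z).
\end{equation}
Differentiating $s$ outside $E$ and $r|b|$ on $E$, we also get
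\begin{equation}\label{dmut}
|\tilde\mu_r|\lesssim\eta_0\mu\Big(\frac N{\tilde s}+\frac1r\Big),\qquad|\tilde\mu_z|\lesssim\eta_0\mu\,\frac{N+|b|}{\tilde s}.
\end{equation}
Finally, set
$$\mathcal A=\int\mu r|\nabla\zeta|^2,\qquad\mathcal N=\int\frac\mu rN^2,\qquad\mathcal Q=\int\frac\mu rQ^2,\qquad\mathcal Z=\int\frac{\eta\mu}rZ^2,$$
$$\mathcal R=\int\frac\mu r\Big(\eta_0(N+Q)^2+\eta(N+Q)Z\Big).$$
The integral $\mathcal N$ is finite because $N=O(r)$ near the axis. The integral $\mathcal Z$ is finite because $\eta\mu Z^2/r\lesssim|\mu'(s)||\tau|^3$. The decay of $W$ removes all boundary terms at infinity below.

\underline{Estimate of $\mathcal Q$.} Consider the vector field
$$X=(X^r,X^z)=\frac{rb^3}{M^2}\,(rb,\,W).$$
It is locally Lipschitz in $\Pi$, with $X^r=Q^2$ and $|X^z|\le|b|Q$. Viewing $X$ as a function of $(r,W,b)$, we find
$$\frac{\partial X^r}{\partial r}+b\,\frac{\partial X^z}{\partial W}=\frac{2rb^4W^2+rb^4(r^2b^2-W^2)}{M^4}=\frac{Q^2}r,\qquad r\Big|\frac{\partial X^r}{\partial W}\Big|+\Big|\frac{\partial X}{\partial b}\Big|\lesssim Q.$$
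Hence the divergence of $X$ in the variables $(r,z)$ equals $Q^2/r+O(QN/r)$. By \eqref{Q} and \eqref{dmut},
$$|X\cdot\nabla\tilde\mu|\lesssim\eta_0\mu\,Q(N+Q)/r.$$
We integrate the divergence of $\tilde\mu X$ over $\{r>\rho\}$, where $\rho>0$. The result is nonpositive, since $X^r\ge0$. Therefore
\begin{equation}\label{h1}
\int_{r>\rho}\frac{\tilde\mu}rQ^2\lesssim\int_{r>\rho}\frac\mu r\big(QN+\eta_0Q^2\big).
\end{equation}
It remains to recover the weight $\mu$. The difference $\mu-\tilde\mu$ vanishes outside $E$. On $E$ we have $|Wb_z|\le|b|N$ and $|W|(|\mu_z|+|\tilde\mu_z|)\lesssim\eta_0\mu(N+|b|)$. Thus, by \eqref{Q},
$$\partial_z\big((\mu-\tilde\mu)Wb\big)=(\mu-\tilde\mu)b^2+O\big(\mu QN+\eta_0\mu Q^2\big).$$
Dividing by $r$, integrating and using $Q\le|b|$, we see that \eqref{h1} also holds with $\mu-\tilde\mu$ in place of $\tilde\mu$. We add the two inequalities, take $\eta_0$ small, and let $\rho\to0$. This gives $\mathcal Q\lesssim\mathcal N$. By the Cauchy-Schwarz inequality it follows that
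\begin{equation}\label{R}
\mathcal R\lesssim\eta_0\mathcal N+(\eta_0\mathcal N\mathcal Z)^{1/2}\lesssim\eta_0^{1/2}(\mathcal N+\mathcal Z).
\end{equation}

\underline{Estimate of $\mathcal N$.} Squaring the first equation of \eqref{BS} gives
$$r\zeta_z^2=r|\nabla^2W|^2+\frac{9a^2}r+4aW_{zz}+\partial_r\big(2raW_{zz}+3a^2\big)-\partial_z\big(2raW_{rz}\big).$$
Here $4|aW_{zz}|\le\frac23(rW_{zz}^2+9a^2/r)$. The two fluxes are $O(|a|N)$ and vanish on the axis. We multiply by $\mu$ and integrate. By \eqref{dmu},
$$\mathcal N\lesssim\mathcal A+\int|\nabla\mu|\,|a|\,N\lesssim\mathcal A+\mathcal R.$$
Combining this with \eqref{R}, we get for small $\eta_0$
\begin{equation}\label{R2}
\mathcal R\lesssim\eta_0^{1/2}(\mathcal A+\mathcal Z).
\end{equation}

\underline{Estimate of the stress term.} Let $F=\dv(2\mu Dv)=\mu\Delta v+2Dv\,\nabla\mu$. Since $\curl(\omega/r^2)=(-\zeta_ze_r+\zeta_re_z)/r$, the left-hand side in the proposition equals $-2\pi I$, where
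$$I=\int\big(\zeta_zF^r-\zeta_rF^z\big).$$
The function $\zeta$ has compact support in $\Pi$, so $I$ is unchanged when a gradient is added to $F$. By \eqref{comp} and \eqref{BS},
\begin{align*}
F^r+4(\mu W)_r&=\mu r\zeta_z+4\mu a+(6W+2ra)\mu_r+2r\tau\mu_z,\\
F^z+4(\mu W)_z&=-\mu r\zeta_r+4\mu\tau+2r\tau\mu_r-2ra\mu_z.
\end{align*}
Using \eqref{dmu} and $|\nabla\zeta|\le N/r$, we obtain
$$I=\mathcal A+4\int\mu\,(a\zeta_z-\tau\zeta_r)+O(\mathcal R).$$
On $E$ we have $0\le\mu-\tilde\mu\le\eta_0\mu\log(\tilde s/s)\le\eta_0\mu r|b|/s$. Hence $(\mu-\tilde\mu)(|a|+|\tau|)\lesssim\eta_0\mu Q$, and we may replace $\mu$ by $\tilde\mu$ in the last integral.

Since $a_z=b_r$, we have
$$a\zeta_z-\tau\zeta_r=\partial_z(a\zeta)+\partial_r(\tau^2-b^2),$$
and both fluxes vanish where $\zeta$ does. Therefore
$$I=\mathcal A+4\int\Big(\tilde\mu_r(b^2-\tau^2)-\tilde\mu_z\,a\zeta\Big)+O(\mathcal R).$$
On $E$, the integrand is $O(\eta_0\mu Q(N+Q)/r)$, by \eqref{Q} and \eqref{dmut}. Outside $E$ we have $\tilde\mu=\mu$ and $r|\zeta|\lesssim s$, and \eqref{ds} gives
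$$-\mu_r\tau^2=\frac{\eta\mu}r\big(2Z^2+O(NZ)\big),\qquad|\mu_r|b^2\lesssim\frac{\eta\mu}r(N+Z)Q,\qquad|\mu_za\zeta|\lesssim\frac{\eta\mu}rN(N+Q+Z).$$
We arrive at
$$I=\mathcal A+8\mathcal Z+O(\mathcal R).$$
The term $8\mathcal Z$ is nonnegative because $\mu$ is nonincreasing. By \eqref{R2}, we conclude that $I\ge\mathcal A/2$ when $\eta_0$ is small enough.
\end{proof}
From now on we fix $\eta_0\le\frac2{11}$ for which Proposition \ref{p2} holds.

\section{Proof of Theorems \ref{th1} and \ref{th2}}\label{S4}
\subsection{A priori estimates}
In this subsection $v$ is one of the approximate solutions of Section \ref{approx}. No constant depends on $\eps$ or $n$.

\subsubsection{Energy estimates}
Testing the equation with $v$ gives
\begin{equation}\label{en}
\frac12\|v(t)\|_2^2+\int_0^t\!\!\int S_\eps(Dv):Dv\,dx\,dt'\le\frac12\|v^0\|_2^2.
\end{equation}
Testing it with $\partial_tv$, and using $\|v\cdot\nabla v\|_2\le\|v\|_6\|\nabla v\|_3$, gives
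\begin{equation}\label{dt}
\int_0^T\|\partial_tv\|_2^2\,dt\le2J_\eps(v(0))+C\int_0^T\|\nabla v\|_2^2\,\|Dv\|_3^2\,dt.
\end{equation}

\subsubsection{Strong estimates}
\begin{prop}\label{a1}
Assume \textup{(H1)}. For every $T>0$, the approximate solution exists on $[0,T]$. Its norm in $L^\infty_TH^1\cap L^2_TH^2$ is bounded in terms of $T$, $k$ and $\|v^0\|_{H^1}$.
\end{prop}
\begin{proof}
We work on the interval of existence intersected with $[0,T]$. The vorticity belongs to $L^2_tH^1$ and its time derivative to $L^2_tH^{-1}$, so we may test its equation with $\chi\omega$. This gives
\begin{multline*}
\frac12\frac d{dt}\|g\|_2^2+\|\nabla g\|_2^2+\int\Big(\frac\chi{r^2}-|\nabla\sqrt\chi|^2\Big)|\omega|^2\\
=\int\delta^2wWg^2+\int w\phi\,(v\cdot\nabla\phi)|\omega|^2+\big\langle\dv\sigma(Dv),\curl(\chi\omega)\big\rangle.
\end{multline*}
Here we used $W\chi+\frac12v\cdot\nabla\chi=\delta^2wW\chi+w\phi\,v\cdot\nabla\phi$.

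Since $\phi_r/r$ is bounded, we have $|\nabla\sqrt\chi|^2\le\chi r^2w^2+C\delta^{-2}$. We also have $r^{-2}-r^2w^2\ge\delta^2w/r^2$. Hence the last two terms on the left are bounded below by $\mathcal D-C\delta^{-2}\|\omega\|_2^2$.

For the remaining stretching term, H\"older's inequality and \eqref{w1} give
$$\|\sqrt w\,g^2\|_2\le\|\sqrt w\,g\|_3\|g\|_6\le\delta^{-1/2}\|g/r\|_2^{1/2}\|g\|_6^{3/2}\lesssim\delta^{-1/2}L^{1/2}\mathcal D.$$
Thus, by \eqref{w3},
$$\int\delta^2w|W|g^2\lesssim\delta^{3/2}L^{3/2}\big(Y^{1/2}+\delta^{-1}\|v^0\|_2\big)\mathcal D.$$
For small $\delta$, this is at most $\frac14\mathcal D$ as long as $Y(t)\le\delta^{-11/4}$.

For the transport term we use $|\nabla\phi|\lesssim\phi^{1/2}$:
$$\int w\phi\,|v|\,|\nabla\phi|\,|\omega|^2\le C\|v\|_2\|g\|_6^{3/2}\big(\delta^{-1}\|\omega\|_2\big)^{1/2}\le\tfrac14\mathcal D+C\delta^{-2}\|v^0\|_2^4\|\omega\|_2^2.$$
The stress term is bounded by Proposition \ref{p1}. We integrate in time, use \eqref{en}, and take the supremum over $z_0$. As long as $Y\le\delta^{-11/4}$, we obtain
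$$Y(t)\le\delta^{-2}\|\omega^0\|_2^2+C_0(1+T)\,\delta^{-9/4}L^4,$$
where $C_0$ depends on $k$ and $\|v^0\|_2$. Fix $\delta$ so small that the right-hand side is less than $\frac12\delta^{-11/4}$. Since $Y$ is continuous, the bound $Y\le\delta^{-11/4}$ then holds throughout.

By \eqref{w3}, it follows that $\|W\|_{L^2(U)}\le C_T$ for every unit cube $U$. Summing over a tiling of $\RR^3$ by such cubes and using \eqref{lap}, we get
\begin{align*}
\frac12\frac d{dt}\|\omega\|_2^2+\|\nabla\omega\|_2^2\le\int W|\omega|^2&\le C_T\sum_U\|\omega\|_{L^2(U)}^{1/2}\|\omega\|_{H^1(U)}^{3/2}\\
&\le\frac12\|\nabla\omega\|_2^2+C_T\|\omega\|_2^2.
\end{align*}
Together with \eqref{en}, this gives the stated bound and the continuation up to time $T$.
\end{proof}

\begin{prop}\label{a2}
Assume \textup{(H2)}. The solution of \eqref{gal} satisfies, for all $t\ge0$,
\begin{equation}\label{ql}
1+q_\lambda(v(t))\le\big(1+q_\lambda(v^0)\big)\exp\big(C\lambda^{5/6}\|v^0\|_2^2\big),
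\end{equation}
where $C$ depends only on $\mu(1)$. For fixed $\lambda$, the integral $\int_0^T\|Dv\|_3^2\,dt$ is bounded uniformly in $n$ and $\eps$.
\end{prop}
\begin{proof}
For fields in $\mathcal C$, an integration by parts gives
$$\big\langle v\cdot\nabla v,\curl(\omega/r^2)-\lambda\Delta v\big\rangle=-\lambda\int W|\omega|^2.$$
The map $\nabla v\mapsto\dv S_\eps(Dv)$ is continuous from $H^1$ to $L^2$. By Lemma \ref{dom}, the identity above, Proposition \ref{p2} and \eqref{W6} therefore extend to $D(B_\lambda)$.

Set $s=|Dv|$, $y=q_\lambda(v)$ and $\mathcal G=\int\mu_\eps(s)|\nabla Dv|^2dx$. Testing \eqref{gal} with $B_\lambda v$ and using \eqref{lap} gives
$$\frac12y'+\lambda\mathcal G\le\lambda\|W\|_6\|\omega\|_{12/5}^2\le C\lambda\|\zeta\|_2\|s\|_{12/5}^2.$$
By (H2) we have $\mu_\eps(s)\ge c\min(1,s^{-2/11})$. Hence the function $\Theta=\min(s,s^{10/11})$ satisfies
$$\|\nabla\Theta\|_2^2\lesssim\mathcal G,\qquad\int_0^\infty\|\Theta\|_2^2\,dt\lesssim\|v^0\|_2^2,\qquad\|\Theta\|_2^2\le y/\lambda,\qquad s\le\Theta+\Theta^{11/10},$$
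where the second bound comes from \eqref{en}. The Gagliardo-Nirenberg inequality gives
$$\|s\|_{12/5}^2\lesssim\|\Theta\|_2^{3/2}\mathcal G^{1/4}+\|\Theta\|_2^{7/5}\mathcal G^{2/5}.$$
By Young's inequality,
$$y'+\lambda\mathcal G\lesssim\lambda\big(\|\zeta\|_2^{4/3}+\|\zeta\|_2^{5/3}\|\Theta\|_2^{1/3}\big)\|\Theta\|_2^2\lesssim\lambda^{5/6}(1+y)\|\Theta\|_2^2,$$
where only an upper bound is meant for the left-hand side. Since $y(0)\le q_\lambda(v^0)$, Gronwall's lemma gives \eqref{ql} and a bound on $\int_0^\infty\mathcal G\,dt$. The last assertion follows from
$$\|s\|_3^2\lesssim\|\Theta\|_2\,\mathcal G^{1/2}+\|\Theta\|_2^{9/10}\mathcal G^{13/20}.\qedhere$$
\end{proof}

\subsection{Existence}
By Propositions \ref{a1} and \ref{a2} and by \eqref{dt}, the approximate solutions are bounded in $L^\infty_TH^1$, and their time derivatives are bounded in $L^2_TL^2$. Along a subsequence, they converge weakly in these spaces, weakly in $H^1$ at every time, and strongly in $C([0,T];L^2_{loc})$. This is enough to pass to the limit in the terms of \eqref{VI} that contain $u$. The remaining terms are
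$$\int_0^t\langle\partial_tv+v\cdot\nabla v,v\rangle=\frac12\|v(t)\|_2^2-\frac12\|v(0)\|_2^2\qquad\text{and}\qquad\int_0^tJ_\eps(v).$$
They are lower semicontinuous, since the initial data converge strongly.

Under (H2), we first let $n\to\infty$, with $\eps$ and $\lambda$ fixed. By convexity, the solution of \eqref{gal} satisfies \eqref{VI} with $J_\eps$ and with the test field $P_nu$. If $u\in L^2(0,t;\mathbb V)$, then $P_nu\to u$ in $L^2_tH^1$, so the limit satisfies \eqref{VI} for such $u$. By density, it does so for $u\in L^2(0,t;\mathbb H\cap H^1)$.

For a general $u$, we average over the rotations about the axis and the reflections in planes containing it. The average is axisymmetric without swirl. Averaging does not change the linear term in \eqref{VI}, and it does not increase $J_\eps(u)$, by convexity. Thus the limit $v_\eps$ is a strong solution for $J_\eps$. Since $J_\eps(P_nv^0)\to J_\eps(v^0)\le J(v^0)$, its bounds do not depend on $\eps$. Under (H1), the approximate solution $v_\eps$ has these properties directly.

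We now let $\eps\to0$, and call $v$ the limit. We have $J_\eps(u)\le J(u)$. For every fixed $\eps_1$ we also have
$$\liminf_{\eps\to0}\int_0^tJ_\eps(v_\eps)\ge\liminf_{\eps\to0}\int_0^tJ_{\eps_1}(v_\eps)\ge\int_0^tJ_{\eps_1}(v).$$
The right-hand side increases to $\int_0^tJ(v)$ as $\eps_1\downarrow0$. Hence $v$ satisfies \eqref{VI}. A diagonal argument in $T$ gives a global strong solution, which inherits the symmetry and the bounds of Propositions \ref{a1} and \ref{a2}.

\subsection{Uniqueness}
Let $v_1$ be a strong solution, and let $v_2$ be a solution with the same data, weak under (H1) and strong under (H2). Set $\bar v=v_1-v_2$. We write \eqref{WI} for $v_2$ with $u=v_1$, and add twice the inequality \eqref{VI} for $v_1$ with $u=\frac12(v_1+v_2)$. This gives, for almost all $t$,
\begin{equation}\label{un}
\frac12\|\bar v(t)\|_2^2+\int_0^t\mathcal F\le\int_0^t\|\nabla v_1\|_2\|\bar v\|_4^2,\qquad\mathcal F=J(v_1)+J(v_2)-2J\Big(\frac{v_1+v_2}2\Big).
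\end{equation}
Under (H1), we have $\mathcal F\ge c\|D\bar v\|_2^2$. Under (H2), the Hessian of $D\mapsto\Psi(|D|)$ is bounded below by $\mu(|D|)$. With $\varrho=|Dv_1|+|Dv_2|$, this gives
$$\mathcal F\ge c\int\min(1,\varrho^{-2/11})\,|D\bar v|^2dx.$$
In the second case $\varrho\in L^\infty_TL^2$, and H\"older's inequality gives $\|\mathbf 1_{\{\varrho>1\}}D\bar v\|_{11/6}^2\le C_T\mathcal F$. So in both cases
$$D\bar v=D_1+D_2,\qquad\|D_1\|_2^2+\|D_2\|_{11/6}^2\le C_T\mathcal F.$$
We cut $\bar v$ at the frequency $2^j$, with $j\ge0$, and use $\bar v=2\Delta^{-1}\dv D\bar v$ for the high frequencies. Bernstein's inequalities give
$$\|\bar v\|_4\lesssim2^{3j/4}\|\bar v\|_2+2^{-j/4}\|D_1\|_2+2^{-5j/44}\|D_2\|_{11/6}.$$
Since $\nabla v_1\in L^\infty_TL^2$, we can fix $j$ so large that the right-hand side of \eqref{un} is at most $\int_0^t(\mathcal F+C_T\|\bar v\|_2^2)$. Gronwall's lemma gives $\bar v=0$. This proves Theorem \ref{th1}.

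Under (H2), uniqueness shows that the solution does not depend on $\lambda$. Taking $\lambda=1$ in \eqref{ql} gives $v\in L^\infty(\RR_+;H^1)$, and letting $\lambda\to0$ gives \eqref{mono}.

\subsection{Inviscid limit}
For $v^0\in H^3$ axisymmetric without swirl, the Euler equations have a unique global solution $v_E\in C(\RR_+;H^3)$, see \cite{UY,Dan}. The function $\zeta_E$ is transported by its flow, so $\|\zeta_E(t)\|_2=\|\zeta^0\|_2$.

The law $\nu h$ satisfies (H2) with the same $\eta_0$, so $v_\nu$ exists and satisfies \eqref{mono}. Since $\mu$ is bounded, we have $J(v_E)\lesssim\|\nabla v_E\|_2^2$. Taking $u=v_E$ in \eqref{WI} gives
$$\frac12\|(v_\nu-v_E)(t)\|_2^2\le\int_0^t\Big(\|\nabla v_E\|_\infty\|v_\nu-v_E\|_2^2+\nu J(v_E)\Big).$$
Hence $\|v_\nu-v_E\|_{L^\infty_TL^2}\le C_T\sqrt\nu$.

Now let $\nu_j\to0$ and $t_j\to t$ in $[0,T]$. The sequence $\zeta_{\nu_j}(t_j)$ is bounded in $L^2$, and it converges to $\zeta_E(t)$ in the sense of distributions away from the axis. It therefore converges weakly in $L^2$. By \eqref{mono},
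$$\|\zeta_{\nu_j}(t_j)\|_2\le\|\zeta^0\|_2=\|\zeta_E(t)\|_2,$$
so the convergence is strong. Since $\zeta_E\in C([0,T];L^2)$, we conclude that $\zeta_\nu\to\zeta_E$ in $L^2$, uniformly on $[0,T]$. This completes the proof of Theorem \ref{th2}. \qed

\end{document}
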